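# Heegaard Floer spectra via higher Waldhausen constructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We glue the higher Waldhausen constructions, the basic examples of $2k$-Segal objects, along triangulations of marked surfaces. The resulting stable $\infty$-categories are defined over the sphere spectrum and carry coherent mapping class group actions. Modulo 2 they are categories of graded modules over the bordered Floer algebras. We use them to refine the Heegaard Floer homology $\widehat{HF}$ of rational homology spheres to an invariant with values in finite spectra.

## 1. Introduction

The higher Segal conditions are due to Dyckerhoff and Kapranov [DK19]. The 2-Segal condition has a well-known geometric use [DK18]: Waldhausen's S-construction can be glued along the triangles of a marked surface, and the result is a model for its Fukaya category.

The S-construction has higher analogs $\mathrm S^{\langle k\rangle}$, which are $2k$-Segal [Pog17, DJW19]. Walde [Wal19] showed that the $2k$-Segal condition is $k$-excision in a heuristic manifold calculus on the cyclic category. This raises the question of what these objects produce on actual surfaces.

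Dyckerhoff, Jasso and Lekili [DJL19] identified $\mathrm S^{\langle k\rangle}_n$ with a Fukaya category of the $k$-th symmetric power of a disk, and proposed to reach other surfaces by gluing. Over the sphere spectrum there is an obstruction. In positive genus and for $k\ge2$, the first Chern class of the symmetric power is not torsion, so its Fukaya category is not even $\mathbb Z$-graded. We get around it as follows.

**Observation.** If one records an integer on each side of an $(n+1)$-gon, then the categories $\mathrm S^{\langle k\rangle}_n$, for all $k$ together, assemble in an essentially unique way into a diagram indexed by the lattice $\mathbb Z^{n+1}$.

Geometrically, the integers replace the symmetric power by its universal abelian cover. Uniqueness supplies all the coherence needed for gluing, and no framing of the surface has to be chosen.

**Theorem 1** (Proposition 4.6, Theorem 5.1). *Let $S$ be a marked oriented surface, and let $\kappa$ assign integers with sum $k$ to its boundary sides. There is a presentable stable $\infty$-category $\mathcal F(S)_\kappa$ with the following properties.*

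1. *If $S$ is an $(n+1)$-gon, it is $\mathrm S^{\langle k\rangle}_n(\mathrm{Sp})$.*
2. *Every triangulation of $S$ presents it as a colimit of tensor products of copies of $\mathrm{Sp}$ and $\mathrm{Fun}(\Delta^1,\mathrm{Sp})$.*
3. *The mapping class group of $S$ acts on it coherently.*

For example:

- For $k=1$, the colimit runs over the universal abelian cover of the dual graph. As in [DK18], it has an $A_2$-quiver at each vertex.
- For $k=2$ and a quadrilateral, five tensor products are glued along a zigzag. Both triangulations give $\mathrm{Fun}(\Delta^2,\mathrm{Sp})$.

Next we identify these categories. Let $\mathcal A(Z,k)$ be the strands algebra with $k$ strands which Lipshitz, Ozsváth and Thurston [LOT18] attach to a pointed matched circle $Z$. By Auroux [Aur10], it computes the partially wrapped Fukaya category of the $k$-th symmetric power. It is graded by a noncommutative group, and we write $\widetilde{\mathcal A}(Z,k)$ for the associated $\mathbb Z$-graded covering category.

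**Theorem 2** (Theorem 6.1). *Let $S$ be the surface of $Z$. Then $\mathcal F(S)_k$ is the category of modules over a spectral category $\mathbb A(Z,k)$ with*
$$\mathbb A(Z,k)\otimes\mathbb F_2\simeq\widetilde{\mathcal A}(Z,k).$$
*The same holds for the arc diagrams of Zarev [Zar09] with at least two points on each segment.*

Thus the graded bordered Floer algebras lift to the sphere spectrum, and the Morita class of the lift depends only on the surface. Handlebodies define objects of these categories, which leads to our main application.

**Theorem 3** (Theorem 7.1). *Every rational homology 3-sphere $Y$ has an associated finite family of finite spectra. Up to reindexing and suspension of its members, the family is an invariant of $Y$. The mod 2 homology groups of its members are the relatively graded groups $\widehat{HF}(Y,\mathfrak s;\mathbb F_2)$ for $\mathfrak s\in\mathrm{Spin}^c(Y)$.*

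Neither the construction nor the proof of invariance uses holomorphic curves. Bordered Floer theory enters only to compute the homology.

Gluing for symmetric powers has been studied with other coefficients. Douglas and Manolescu [DM14] and Manion and Rouquier [MR20] glue strands algebras in characteristic 2. Dai [Dai25] constructs sectorial decompositions of symmetric powers. Closest to Theorem 1 is the work of Shende and Zhou [SZ26], who prove gluing for the geometric Fukaya categories with 2-periodic integral coefficients.

The idea that a side of a surface acts by a square-zero functor is already in [DM14, MR20, SZ26]. Complexes of stable $\infty$-categories and their lax cones are studied in [CDW23]. For $k=1$, the passage to the sphere spectrum is due to Lurie [Lur15]. Manolescu and Sarkar [MS21] attach spectra to grid diagrams of knots and conjecture their invariance. Analytic Floer homotopy theory [Lar21] offers another possible route to Heegaard Floer spectra, with which we make no comparison.

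### 1.1. Methods and structure of the paper

Section 2 explains the heuristics and is not used in the proofs. Section 3 contains our main tool, a rigidity lemma. It says that certain diagrams which commute up to suspension can be made coherent in essentially one way. We apply it to polygons in Section 4 and glue in Section 5. The same lemma gives the comparison with strands algebras in Section 6. Section 7 treats 3-manifolds.

### 1.2. Categorical conventions

We use $\infty$-categories as in [HTT, HA]. Fix a nonzero $\mathbb E_\infty$-ring $R$. The cases of interest are the sphere spectrum and $\mathbb F_2$.

Let $\mathrm{Pr}$ be the symmetric monoidal $\infty$-category of presentable stable $R$-linear $\infty$-categories and colimit preserving $R$-linear functors. Its unit is $\mathrm{Mod}=\mathrm{Mod}_R$. The right adjoint of $f$ is denoted $f^*$. A colimit in $\mathrm{Pr}$ is the limit of the diagram of right adjoints.

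We write $\mathrm{Hom}$ for mapping $R$-modules and $\mathrm{Pic}$ for the space of invertible modules. Generation means generation under colimits and desuspensions. For objects or functors, $f\sim g$ means that $f\simeq\lambda\otimes g$ for some $\lambda\in\mathrm{Pic}$. In the two cases of interest, this is equivalence up to suspension.

## 2. A "manifold calculus" for marked surfaces

The following dictionary motivates our definitions.

- An object of weight $k$ lives on configurations of $k$ "particles". Among $k+1$ disjoint regions, one contains no particle. This is $k$-excision.
- Each particle is tied to the boundary by a "string", which is recorded only homologically. The integer on a side counts the strings crossing it.
- The functor $d_h$ inserts a particle through the side $h$. A strip holds at most one particle, so $d_h^2=0$.
- Without strings, the functors of different sides commute only up to suspension. With strings, they are indexed by a contractible space, and the discrepancy can be absorbed.

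## 3. Preliminaries

### 3.1. Complexes, contractions and cylinders

Let $H$ be a finite set, and give $\mathbb Z^H$ the product order. The **weight** of $a\in\mathbb Z^H$ is $|a|=\sum_h a_h$. We write $e_I$ for the indicator function of $I\subseteq H$.

An **$H$-complex** is a functor $X\colon\mathbb Z^H\to\mathrm{Pr}$ such that all functors $X_a\to X_{a+2e_h}$ are zero. We call the $X_a$ its **levels**, and write $d_I\colon X_a\to X_{a+e_I}$ for the structure functors.

The **contraction** of $X$ along two distinct elements of $H$ is the complex in the remaining directions given by
$$a\longmapsto\operatorname*{colim}_{i+j\le0}X_{(a,i,j)}.$$
The zigzag $i+j\in\{-1,0\}$ is cofinal in the indexing poset. To **glue** two complexes, we contract their external tensor product. Different contractions commute.

We often use the following remark. If a diagram on a poset vanishes outside an upward closed subset, then its colimit can be computed on that subset. The same holds for the limit of a contravariant diagram.

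For $d\colon A\to B$ in $\mathrm{Pr}$, let $\mathrm{Cyl}(d)$ be the category of pairs $(u,x)\in A\times B$ equipped with a map $du\to x$. It comes with fully faithful functors
$$j(x)=(0,x),\qquad j'(u)=(u,du),\qquad j''(u)=(u,0)$$
and quotient functors
$$c'(u,x)=\mathrm{cofib}(du\to x),\qquad c''(u,x)=x.$$
The kernels of $c'$ and $c''$ are the images of $j'$ and $j''$, respectively.

By passing to right adjoints, we see that $\mathrm{Cyl}(d)$ is the pushout of $d$ and the functor $A\to\mathrm{Fun}(\Delta^1,A)$, $u\mapsto(0\to u)$. Hence a functor $F$ out of $\mathrm{Cyl}(d)$ amounts to the functors $Fj$ and $Fj'$ together with a transformation $Fjd\to Fj'$. In particular,
$$\mathrm{End}(F)\simeq\mathrm{End}(Fj)\times_{\mathrm{Hom}(Fjd,Fj')}\mathrm{End}(Fj').\tag{3.1}$$

### 3.2. The rigidity lemma

Call a functor $f$ **exceptional** if $R\to\mathrm{End}(f)$ is an equivalence. This property is preserved by precomposition with a quotient functor and by postcomposition with a fully faithful functor.

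A **projective diagram** on a poset $Q$ consists of categories $X_a\in\mathrm{Pr}$ and $\sim$-classes of functors $X_{ab}\colon X_a\to X_b$ for $a\le b$, such that $X_{aa}\sim\mathrm{id}$ and $X_{bc}X_{ab}\sim X_{ac}$. Let $K$ be the simplicial complex of chains $a_0<\dots<a_r$ with $X_{a_0a_r}\ne0$. We call the diagram **tight** if every $X_{ab}$ is zero or exceptional and $K$ is contractible.

A **lift** is a functor $Q\to\mathrm{Pr}$ with the given objects and with arrows in the given classes. Morphisms of lifts are natural equivalences whose components are $\sim\mathrm{id}$.

**Lemma 3.1** (Rigidity). *The space of lifts of a tight projective diagram is equivalent to $B\mathrm{Pic}$, by evaluation at any vertex of $K$.*

*Proof.* Let $\mathcal E\subseteq Q\times\mathrm{Pr}$ be the subcategory with objects $(a,X_a)$ and with morphisms in the classes $X_{ab}$. Lifts are the sections of the inner fibration $\mathcal E\to Q$.

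For $a\le b$, the mapping space of $\mathcal E$ from $a$ to $b$ is contractible if $X_{ab}=0$. Otherwise it is a $\mathrm{Pic}$-torsor, since $V\mapsto V\otimes f$ is fully faithful on perfect modules when $f$ is exceptional.

View $K$ as a simplicial subset of $Q$. For a simplex outside $K$, the mapping space from its first to its last vertex is contractible, so every lift of its boundary extends. The same applies to simplices of $Q\times\Delta^m$ outside $K\times\Delta^m$. Therefore restriction of sections from $Q$ to $K$ is a trivial Kan fibration.

Over a simplex of $K$, composition is an equivariant map of $\mathrm{Pic}$-torsors in each variable. So every edge over that simplex is both Cartesian and coCartesian. Thus $\mathcal E\times_QK\to K$ is a Kan fibration with fiber $B\mathrm{Pic}$. Its base is contractible, which proves the claim. ∎

**Lemma 3.2.** *Let $Q=\mathbb Z^m$ with $m\ge1$. Suppose that $X_{ab}\ne0$ exactly when $b-a\in\{0,1\}^m$ and both weights lie in a fixed interval of at least $m$ consecutive integers. Then $K$ is contractible.*

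*Proof.* The chains with $a_r-a_0\in\{0,1\}^m$ form the standard triangulation of $\mathbb R^m$. Projection along $(1,\dots,1)$ maps it simplicially onto a triangulation of $\mathbb R^{m-1}$.

The vertices over a closed $r$-simplex form a doubly infinite chain. The simplices over it are the subsets of $r+2$ consecutive elements of this chain. The part lying in $K$ is the full subcomplex on a nonempty interval, which collapses to a point. Quillen's fiber lemma gives $K\simeq\mathbb R^{m-1}$. ∎

## 4. Polygon complexes

### 4.1. Triangles and ears

Put $\mathsf T_0=\mathsf T_2=\mathrm{Mod}$ and $\mathsf T_1=\mathrm{Fun}(\Delta^1,\mathrm{Mod})$, and let all other $\mathsf T_w$ be zero. In $\mathsf T_1$ we have the cofiber sequence
$$L_1=(0\to R)\ \longrightarrow\ L_2=(R=R)\ \longrightarrow\ L_3=(R\to0).$$
For $i\in\mathbb Z/3$, let $d_i\colon\mathsf T_0\to\mathsf T_1$ send $R$ to $L_i$. Let $d_i\colon\mathsf T_1\to\mathsf T_2$ be $\mathrm{Hom}(L_{i+1},-)$, which is the quotient by $L_i$.

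Then $d_i^2=0$, and $d_id_l\sim\mathrm{id}_{\mathrm{Mod}}$ for $i\ne l$. We obtain a projective diagram $a\mapsto\mathsf T_{|a|}$ on $\mathbb Z^3$. Its nonzero arrows are exceptional: for the identity of $\mathsf T_1=\mathrm{Cyl}(\mathrm{id})$ use (3.1). So it is tight by Lemma 3.2.

A **triangle complex** is a complex equivalent to a lift of this diagram. By Lemma 3.1, there is exactly one up to equivalence. The autoequivalence $(u\to v)\mapsto(v\to v/u)$ permutes the $L_i$ cyclically up to suspension. Hence the notion depends only on the cyclic order of the three sides.

**Definition 4.1.** Let $P$ be an oriented polygon with set of sides $H$, where $|H|\ge3$. A **polygon complex** on $P$ is an $H$-complex equivalent to one glued from triangle complexes along some triangulation of $P$. A **pointing** of it is an equivalence $\mathrm{Mod}\simeq X_0$.

The goal of this section is the following precise form of the Observation.

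**Theorem 4.2.** *The space of pointed polygon complexes on $P$ is contractible.*

We first compute the effect of attaching an ear.

**Lemma 4.3.** *Let $X$ be any complex and $h$ one of its directions. Glue to it a triangle complex whose sides, in cyclic order, are $\bar h,h',h''$, pairing $h$ with $\bar h$. The result $X^+$ satisfies*
$$X^+_{(a,p,q)}\simeq\mathrm{Cyl}\big(d_h\colon X_{(a,p+q-1)}\to X_{(a,p+q)}\big),$$
*naturally in the remaining coordinates $a$. Moreover $d_{h'}\sim j'c'$ and $d_{h''}\sim j''c''$.*

*Proof.* Suppress $a$ and put $m=p+q$. We have to compute the colimit of
$$X_m\otimes\mathsf T_0\leftarrow X_{m-1}\otimes\mathsf T_0\to X_{m-1}\otimes\mathsf T_1\leftarrow X_{m-2}\otimes\mathsf T_1\to X_{m-2}\otimes\mathsf T_2\leftarrow X_{m-3}\otimes\mathsf T_2\to0.$$
The first pushout is the cylinder. The second divides it by the image of $X_{m-2}\otimes L_{\bar h}$, and the third by the image of $X_{m-3}\otimes\mathsf T_2$. Both images vanish because $d_h^2=0$.

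By construction $d_{h'}j\sim j'$. So $d_{h'}$ kills the image of $j'$ and factors through $c'$. Since $c'j\simeq\mathrm{id}$, this gives $d_{h'}\sim j'c'$. The argument for $h''$ is the same. ∎

### 4.2. Rigidity of polygon complexes

Suppose that $X_{a-e_I}\simeq\mathrm{Mod}$ has weight zero. The image of its generator under $d_I$ is the **monomial** $L_I\in X_a$. It is well defined up to $\sim$.

**Proposition 4.4.** *Let $X$ be a polygon complex on an $(n+1)$-gon.*

1. *Its levels vanish outside the weights $0,\dots,n$. In weights $0$ and $n$ they are equivalent to $\mathrm{Mod}$.*
2. *Every $d_I$ between levels with weights in $[0,n]$ is exceptional. This includes $I=\varnothing$.*
3. *The monomials are compact generators. An autoequivalence of a level which preserves each monomial up to $\sim$ is $\sim\mathrm{id}$.*

*Proof.* We induct by attaching ears. For the triangle, (1) and (2) were noted above, and (3) follows from the last paragraph of this proof applied to $\mathrm{Cyl}(\mathrm{id})$.

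Let $X^+$ have $n+1$ sides, and assume the claims for $X$. Write a level of $X^+$ of weight $k$ as $\mathrm{Cyl}(d\colon A\to B)$. Claim (1) is immediate.

For (2), put $J=I\setminus\{h',h''\}$. If $I\ne J$, then up to $\sim$ the functor $d_I$ is one of
$$j'd_Jc',\qquad j''d_Jc'',\qquad j''d_{J\cup h}c'.$$
These are exceptional by induction. If $I=J$, then (3.1) gives
$$\mathrm{End}(d_I)\simeq\mathrm{End}(d_I|_B)\times_{\mathrm{End}(d_hd_I|_A)}\mathrm{End}(d_I|_A).$$
Each term is $R$ or $0$. The left one is $R$ if and only if $k+|I|<n$, and the right one if and only if $k>0$. The middle one is $R$ if and only if both conditions hold. At least one of them holds, since $|I|<n$. So the pullback is $R$.

For (3), let $J$ be a set of sides of $X$ not containing $h$. The following objects are monomials of $X^+$:
$$jL_J\sim L_J,\qquad j'L_J\sim L_{J\cup h'},\qquad j''L_J\sim L_{J\cup h''},\qquad j'L_{J\cup h}\sim L_{J\cup\{h',h''\}}.$$
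Moreover $jL_{J\cup h}$ is the fiber of a generator of $\mathrm{Hom}(j'L_J,j''L_J)\simeq\mathrm{End}(L_J)\simeq R$. This proves generation.

It also shows that an autoequivalence $\varphi$ as in (3) preserves the images under $j$ and $j'$ of all monomials. By induction, $\varphi j\simeq\lambda\otimes j$ and $\varphi j'\simeq\mu\otimes j'$ for invertible modules $\lambda,\mu$.

The remaining datum of $\varphi$ is a transformation $\lambda\otimes d\to\mu\otimes d$. It is an equivalence, because $\varphi$ is fully faithful and $\mathrm{Hom}(jx,j'u)\simeq\mathrm{Hom}(x,du)$. If $A$ or $B$ is zero, there is nothing more to show. Otherwise $d$ is exceptional, so the transformation comes from an equivalence $\lambda\simeq\mu$. Hence $\varphi\simeq\lambda\otimes\mathrm{id}$. ∎

In particular, the projective diagram underlying a polygon complex is tight.

**Lemma 4.5** (Flip). *The two triangulations of a quadrilateral give equivalent complexes.*

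*Proof.* Number the sides $0,1,2,3$ cyclically. Let $X$ be the complex with ears $\{1,2\}$ and $\{3,0\}$. By Lemma 4.3, its levels of weights 1 and 2 are equivalent to $\mathrm{Fun}(\Delta^2,\mathrm{Mod})$, with the following monomials.

| | $(0,0,R)$ | $(0,R,0)$ | $(R,0,0)$ | $(R,R,R)$ | $(0,R,R)$ | $(R,R,0)$ |
|---|---|---|---|---|---|---|
| weight 1 | $L_0$ | $L_3$ | $L_2$ | $L_1$ | | |
| weight 2 | $L_{30}$ | $L_{23}$ | $L_{12}$ | $L_{01}$ | $L_{13}$ | $L_{02}$ |

Consider the autoequivalence $(x\to y\to z)\mapsto(y/x\to z/x\to\Sigma x)$. Up to suspension, it permutes the first four columns cyclically and swaps the last two. In both rows it therefore lowers all indices by one.

The complex $X'$ of the other triangulation arises from $X$ by rotating the labels. So there are equivalences $\varphi_a\colon X_a\to X'_a$ which match the monomials.

Every side $h$ lies in an ear of each triangulation. By Lemma 4.3, in both complexes $d_h$ is a quotient functor onto a level $W$ of a triangle complex, followed by a fully faithful functor. Its kernel and its image are generated by the monomials containing $h$. Every monomial of $W$ is the image of a monomial.

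Hence $\varphi d_h\varphi^{-1}$ and the functor $d_h$ of $X'$ differ by an autoequivalence of $W$ which preserves monomials. By Proposition 4.4(3), they agree up to $\sim$. Thus $X$ and $X'$ lift the same tight projective diagram, and Lemma 3.1 applies. ∎

*Proof of Theorem 4.2.* Triangulations are connected by flips, so all polygon complexes on $P$ are equivalent. An automorphism of such a complex preserves monomials, so its components are $\sim\mathrm{id}$. By Lemma 3.1, evaluation at $0$ identifies the space of polygon complexes with $B\mathrm{Pic}=B\mathrm{Aut}(\mathrm{Mod})$. The space of pointed ones is the fiber of this map. ∎

### 4.3. Polygon complexes are Waldhausen constructions

Let $\mathrm P_{n,k}$ be the poset of tuples $1\le i_1\le\dots\le i_k\le n$. Let $\mathcal S_{n,k}$ be the category of $\mathrm{Mod}$-valued presheaves on it which vanish on tuples with a repetition. Restriction to a slice identifies $\mathrm S^{\langle k\rangle}_n(\mathrm{Mod})$ with $\mathcal S_{n,k}$ [DJW19, §2].

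For a $k$-element subset $I\subseteq\{1,\dots,n\}$, let $F_I\in\mathcal S_{n,k}$ corepresent evaluation at $I$. We say that $I$ **interlaces** $J$ if
$$i_1\le j_1<i_2\le j_2<\dots<i_k\le j_k.$$

**Proposition 4.6.** *Label the sides of a polygon $r,n,n-1,\dots,1$ in cyclic order. Every level of weight $k$ of a polygon complex is equivalent to $\mathcal S_{n,k}$, in such a way that:*

1. *for $r\notin I$, the monomial $L_I$ is $\sim$ the presheaf with value $R$ at $I$ and zero elsewhere;*
2. *$d_r^*$ is $\sim$ restriction along the map which appends $n$ to a tuple.*

*Moreover, $\mathrm{Hom}(F_I,F_J)$ is free on the arrow $I\le J$ if $I$ interlaces $J$, and is zero otherwise.*

*Proof.* For $n=2$ this is the definition of the triangle complex. For the inductive step, attach an ear to the old side $r$, with $(h',h'')=(r,n)$.

The tuples ending in $(n,n)$ form an upward closed subset on which our presheaves vanish, so they can be discarded. What remains of $\mathrm P_{n,k}$ is the mapping cylinder of the map $t\colon\mathrm P_{n-1,k-1}\to\mathrm P_{n-1,k}$ which appends $n-1$.

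Thus an object $y\in\mathcal S_{n,k}$ consists of $u=y(-,n)$, of $x=y|_{\mathrm P_{n-1,k}}$, and of a map $u\to x\circ t$. By (2) for $n-1$, this is the cylinder of Lemma 4.3. The functors $j$ and $j''$ are extensions by zero, which gives (1). The right adjoint of $j'c'$ is $(u,x)\mapsto(0,u)$, which gives (2).

Finally, $F_I=jF_I$ for $n\notin I$, and $F_{J\cup n}=j'F_J$. The last claim follows by induction from $\mathrm{Hom}(jx,j'u)\simeq\mathrm{Hom}(x,du)$ and $\mathrm{Hom}(j'u,jx)=0$. ∎

So the $F_I$ form a finite full exceptional collection with perfect mapping modules, and the monomials avoiding $r$ generate. Let $E_I$ be the image of $F_I$ under the Serre functor. Then $\mathrm{Hom}(E_I,E_J)\simeq\mathrm{Hom}(F_I,F_J)$. For $r\notin J$, the module $\mathrm{Hom}(L_J,E_I)$ is invertible if $I=J$ and zero otherwise. We record three consequences.

- **(E1)** Every object $y$ has a finite filtration with layers $\sim\mathrm{Hom}(L_I,y)\otimes E_I$.
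- **(E2)** An object is compact if and only if its mapping modules from a set of compact generators are perfect.
- **(E3)** For $h\ne r$, we have $d_h^*E_I\sim E_{I\setminus h}$ if $h\in I$, and $d_h^*E_I=0$ otherwise.

## 5. Gluing along tessellations

### 5.1. The invariant of a marked surface

A **marked surface** is a compact oriented surface $S$ with a finite set of marked points which is the vertex set of some ideal triangulation. We also write $\partial S$ for its set of boundary sides. The mapping class group $\mathrm{Mcg}(S)$ fixes the boundary pointwise.

A **tessellation** $T$ is an isotopy class of systems of disjoint arcs between marked points which cut $S$ into polygons, each with at least three sides and no interior marked point. The poset of tessellations is contractible [Har86], [DK18, §3.3].

A **flux** $a$ assigns an integer to each side of each polygon of $T$. Fix $\kappa\in\mathbb Z^{\partial S}$. The **slack** of $a$ on an interior arc with sides $h,h'$ is $-a_h-a_{h'}$. On a boundary side $h$ it is $\kappa_h-a_h$.

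Let $Q(T,\kappa)$ be the poset of fluxes whose slacks are all nonnegative. The subposet $Q^=(T,\kappa)$ of fluxes without slack on the boundary is cofinal.

**Theorem 5.1.** *Every marked surface $S$ has a $\partial S$-complex $\mathcal F(S)$ with a coherent action of $\mathrm{Mcg}(S)$. For every tessellation $T$ and every choice of pointed polygon complexes $X^P$ on its polygons, there is an equivalence*
$$\mathcal F(S)_\kappa\simeq\operatorname*{colim}_{a\in Q(T,\kappa)}\ \bigotimes_PX^P_a,\tag{5.1}$$
*natural in $\kappa$.*

*Proof.* A *piece* of $T$ is either $S$ or a polygon of a tessellation $T'\subseteq T$. We define an ordinary colored operad $\mathcal O(T)$. Its colors are the pairs $(P,a)$ of a piece $P$ and an element $a\in\mathbb Z^{\partial P}$.

There is at most one operation $((P_i,a_i))_i\to(P,a)$. It exists if and only if the following two conditions hold.

- The $P_i$ are subpieces of $P$ with no polygon of $T$ in common.
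- The flux which equals $a_i$ on $\partial P_i$ and zero elsewhere lies in $Q(T|_P,a)$.

These conditions are stable under composition. For $T'\subseteq T$, the operad $\mathcal O(T')$ is a full suboperad of $\mathcal O(T)$.

Let $\mathcal O_0(T)$ be the full suboperad on the polygons of $T$. It has only nullary and unary operations. An algebra over it in $\mathrm{Pr}$ is a family of functors $X^P\colon\mathbb Z^{\partial P}\to\mathrm{Pr}$ together with functors $\mathrm{Mod}\to X^P_0$.

Operadic left Kan extension [HA, §3.1.3] embeds these algebras fully faithfully into $\mathcal O(T)$-algebras. The value of the extension at $(P,a)$ is a colimit over families of polygons in $P$ with fluxes. The families containing all polygons of $P$ are cofinal, since extension by zero is left adjoint to their inclusion. So this value is the colimit (5.1) for $P$.

Let $\mathcal Z(T)$ be the space of $\mathcal O(T)$-algebras which are Kan extended from pointed polygon complexes. By Theorem 4.2 it is contractible.

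For $T'\subseteq T$, restriction maps $\mathcal Z(T)$ to $\mathcal Z(T')$. Indeed, gluing polygon complexes along a tree gives a polygon complex. It is pointed, because only the zero flux contributes to its level $0$. The restricted algebra is again Kan extended, because the colimits can be computed in two stages.

The group $\mathrm{Mcg}(S)$ acts strictly on the poset of tessellations and on the diagram of operads $\mathcal O(T)$. Hence $\mathcal Z$ is a contravariant functor on the action category. Evaluation at the colors $(S,\kappa)$ is a natural map from $\mathcal Z$ to the space of $\partial S$-complexes. Since the poset and all the $\mathcal Z(T)$ are contractible, the colimit of $\mathcal Z$ is $B\mathrm{Mcg}(S)$. The induced map out of it is the required complex with its action. ∎

By grouping terms, (5.1) remains valid for any system of arcs contained in a tessellation. The polygons are then replaced by the complementary surfaces $V$, and the polygon complexes by the $\mathcal F(V)$. This is the **gluing formula**. The construction commutes with change of the ring $R$.

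Write $\iota_a$ for the insertion functors of (5.1). They preserve compact objects, and $\iota_a=0$ if some slack of $a$ is at least 2. An object $x$ is the compatible family of its **components** $x_a=\iota_a^*x$, and
$$\mathrm{Hom}(x,y)\simeq\lim_a\mathrm{Hom}(x_a,y_a).\tag{5.2}$$
Every flux has only finitely many fluxes above it. So (5.2) is a finite limit whenever almost all its terms vanish. The **support** of $x$ is the set of $a$ with $x_a\ne0$.

### 5.2. Excision and translations

The heuristic calculus of Section 2 now takes a precise form. Let $|\kappa|=k\ge0$, and let $P_0,\dots,P_k$ be distinct polygons of $T$. For $J\subseteq\{0,\dots,k\}$, let $\mathcal F^J$ be the colimit over those $a\in Q^=$ which have weight $\le0$ on $P_i$ for all $i\in J$.

**Proposition 5.2.** *The cube $J\mapsto\mathcal F^J$, with final vertex $\mathcal F(S)_\kappa$, is coCartesian.*

*Proof.* The conditions define downward closed subsets of $Q^=$. So the colimit of the punctured cube is the colimit over their union. A flux outside the union has total weight at most $k$, and positive weight on $k+1$ polygons. It therefore has negative weight on some polygon, as do all fluxes below it. Hence the diagram is left Kan extended from the union. ∎

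For ears of a polygon, this is a cube of the shape which encodes the $2k$-Segal condition in [Wal19].

From now on, **all marked points lie on the boundary**. Then $H_1(S)$ is the group of cycles in the dual graph of $T$, and it acts on $Q(T,\kappa)$ by translation.

The translate of a triangle complex by a vector of weight zero is again a triangle complex. The same follows for polygon complexes. Equivalences between polygon complexes are unique up to $\mathrm{Pic}$. So every $t\in H_1(S)$ defines an autoequivalence $\tau_t$ of $\mathcal F(S)_\kappa$ which translates supports by $t$. By the same uniqueness, its $\sim$-class is unchanged when $T$ is refined, and hence does not depend on $T$.

### 5.3. Finite = compact

Call an object **finite** if its components are compact and its support is finite.

This does not depend on $T$. Indeed, for $T'\subseteq T$, the map $Q(T,\kappa)\to Q(T',\kappa)$ has only finitely many nonzero terms of (5.1) in each fiber. The images of these terms generate the corresponding term for $T'$, and (E2) applies. The same argument applies to objects with compact components whose support is finite modulo a given subgroup of $H_1(S)$.

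**Proposition 5.3.** *An object of $\mathcal F(S)_\kappa$ is compact if and only if it is finite.*

*Proof.* Finite objects are compact by (5.2), and they form a thick subcategory. It remains to find a set of finite generators.

We may assume that $S$ is connected. We may also add marked points to the boundary. This amounts to attaching ears, and $j$ is fully faithful and preserves compact objects. We induct on the rank of $H_1(S)$, the case of a polygon being clear.

After adding enough marked points, we can find a triangle with a boundary side $r$ and an apex $m$ not on $r$, whose removal leaves a connected surface $S'$ of smaller rank with at least four sides. Write the sides of the triangle as $\bar1,h',r$ in cyclic order. Let $1$ and $2$ be the sides of $S'$ glued to $\bar1$ and $h'$. The side $2$ ends at $m$, so its successor in $\partial S'$ is different from $1$ and $2$.

First glue along $1$. By Lemma 4.3, an object is a pair $(u,x)$ with a map $u\to d_1^*x$. Up to $\sim$,
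$$d_{h'}^*(u,x)=(0,u),\qquad d_2^*(u,x)=(d_2^*u,d_2^*x).$$
Now contract $2$ with $h'$. We obtain sequences $(u_i,x_i)_{i\in\mathbb Z}$ with equivalences $d_2^*(u_i,x_i)\simeq(0,u_{i+1})$. The $u_i$ can be eliminated, since $(d_2^*)^2=0$.

So $\mathcal F(S)_\kappa$ is the category of sequences $(x_i)$ in suitable levels of $\mathcal F(S')$, equipped with maps $\Phi x_i\to x_{i+1}$, where $\Phi\sim d_1d_2^*$. It is generated by the sequences
$$(\dots,0,y,\Phi y,\Phi^2y,\dots)$$
with $y$ compact.

Choose a triangulation of $S'$ in which $2$ and its successor form an ear. In the resulting cylinder, both the kernel and the image of $d_2^*$ equal the image of $j$. This subcategory is preserved by $d_1$. Hence $d_2^*d_1d_2^*=0$ and $\Phi^2=0$.

The functor $d_2^*$ preserves finite objects, and $d_1$ preserves compact ones. By induction, $y$ and $\Phi y$ are finite. By (E1) for the triangle with root $r$, the components of the sequence are built from those of $y$ and $\Phi y$. So the sequence is finite. ∎

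## 6. Strands algebras

### 6.1. Statement

Call a tessellation **formal** if each polygon has exactly one boundary side $r$. Number the other sides of each polygon as in Proposition 4.6. These linearly ordered sets, matched in pairs by the arcs of $T$, form an arc diagram $Z$. All diagrams in Theorem 2 arise in this way.

We recall the strands algebras over $\mathbb F_2$ [LOT18, Zar09]. A **diagram** between $k$-element subsets $I,J\subseteq\{1,\dots,n\}$ is a bijection $f\colon I\to J$ with $f(i)\ge i$. Its fixed points are called horizontal strands, and the other strands are called moving. Let $\mathrm{inv}(f)$ be its number of crossings.

The product of two diagrams is their composite if the crossing numbers add, and zero otherwise. The differential is the sum of those resolutions of a crossing which lower $\mathrm{inv}$ by one. For several segments, take the tensor product.

The algebra $\mathcal A(Z,k)$ has an idempotent for each set of $k$ arcs. A basis element is specified by a set $\rho$ of moving strands together with a set of arcs not touched by $\rho$. The strands of $\rho$ start on distinct arcs and end on distinct arcs. The basis element is the sum of all diagrams obtained from $\rho$ by adding a horizontal strand at one of the two points of each specified arc.

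Call $b\in Q^=(T,\kappa)$ **admissible** if it has weight zero on each polygon and all its slacks are 0 or 1. The arcs with slack 1 form a set $s(b)$ of size $k=|\kappa|$.

The dg category $\widetilde{\mathcal A}(Z,k)$ has the admissible fluxes as objects. Its morphisms $b\to b'$ are spanned by the basis elements from $s(b)$ to $s(b')$ with
$$b'-b=e_{\mathrm{start}(\rho)}-e_{\mathrm{end}(\rho)}.$$
The homological degree of a basis element is computed from any of its summands $f\colon I\to J$, with $a=b+e_I$, as
$$\deg_a(f)=\mathrm{inv}(f)-\sum_{i\in I}\ \sum_{i<l\le f(i)}a_l.\tag{6.1}$$
We will see in §6.2 that the choice of summand does not matter.

**Theorem 6.1.** *For a formal tessellation, $\mathcal F(S)_\kappa$ has compact generators $G_b$ indexed by the admissible fluxes. They are compatible with change of $R$. For $R=\mathbb F_2$ and suitable suspensions, the full subcategory on them is equivalent to $\widetilde{\mathcal A}(Z,k)$.*

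Theorem 2 follows: take $\mathbb A(Z,k)$ to be the full spectral subcategory on the $G_b$.

**Remark 6.2.** For a pointed matched circle, let $\mu(f)$ be the Maslov component of the grading of [LOT18]. Let $m([f],b)$ be the sum of the average multiplicities of $f$ at the points $l$, weighted by $b_l$. Formula (6.1) rearranges to
$$\deg(f)=\mu(f)-m([f],b)+\tfrac14\big(\|b'\|^2-\|b\|^2\big).$$
The middle term is the cocycle which defines the noncommutative grading group, and the last term is a coboundary. So $\widetilde{\mathcal A}(Z,k)$ is the covering category associated with that grading.

### 6.2. One polygon

Let $R=\mathbb F_2$. Fix a polygon complex $X$ and the flux $\kappa_r$ on its root side $r$.

For $a\in\mathbb Z^n$, let $\mathsf A_a$ be the dg category of diagrams between subsets of size $|a|+\kappa_r$, graded by (6.1), with a zero object adjoined. Define $\partial_h\colon\mathsf A_a\to\mathsf A_{a-e_h}$ to delete a horizontal strand at $h$. It sends diagrams without such a strand, and subsets not containing $h$, to zero.

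Horizontal strands are not created by products or resolutions. The number of strands passing over $h$ is additive under products and unchanged by resolutions among the other strands. So $\partial_h$ respects products and differentials. It lowers both terms of (6.1) by that number of strands, so it preserves degrees. The $\partial_h$ commute strictly and square to zero.

**Lemma 6.3.** *The diagram of derived categories $(D(\mathsf A_a),\partial_h)$ on $(\mathbb Z^n)^{\mathrm{op}}$ is equivalent to the diagram $(X_{(\kappa_r,a)},d_h^*)$.*

*Proof.* The complex of diagrams from $I$ to $J$ is acyclic unless $I$ interlaces $J$. In that case it is spanned by the diagram without crossings [LOT15, §4.1], [DJL19]. Proposition 4.6 therefore gives equivalences $D(\mathsf A_a)\simeq X_{(\kappa_r,a)}$ which send $I$ to a suspension of $E_I$.

The diagram of the $d_h^*$ is tight, by Proposition 4.4 and Lemma 3.2. By Lemma 3.1, it suffices to show that $\partial_h\sim d_h^*$.

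Place $h$ in an ear, or argue directly if $n=2$. This shows that $d_h^*$ is a quotient functor followed by a fully faithful one. By (E1) and (E3), its kernel is generated by the $E_I$ with $h\notin I$. Its image $W$ is generated by the $E_J$ with $h\notin J$.

The functor $\partial_h$ kills this kernel and lands in $W$. Hence $\partial_h\simeq\psi d_h^*$ for an endofunctor $\psi$ of $W$ with $\psi E_J\sim E_J$.

The morphisms between these $E_J$ are generated by the arrows which move one element by one step in $\{1,\dots,n\}\setminus h$. We claim that each such arrow lies in the image of $\psi$. A step which does not jump over $h$ is $\partial_h$ of the same step with a horizontal strand added. For the jump, consider the two steps
$$K\cup\{h-1,h\}\xrightarrow{\ f\ }K\cup\{h-1,h+1\}\xrightarrow{\ g\ }K\cup\{h,h+1\}.$$
Their composite is the boundary of the diagram in which $h-1\mapsto h+1$ crosses a horizontal strand at $h$. This defines a map from the cone of $f$ to the last object. The functor $\partial_h$ sends that map to the jump, which proves the claim.

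So $\psi$ is surjective on the graded morphism spaces between the $E_J$. These have dimension at most one, so $\psi$ is bijective on them. The quiver of steps is connected, so $\psi$ suspends all the $E_J$ equally. After undoing this suspension, $\psi$ is the identity on the ordinary $\mathbb F_2$-linear category spanned by the $E_J$. Hence $\psi\sim\mathrm{id}$. ∎

### 6.3. Proof of Theorem 6.1

*Generators.* Let $R$ be arbitrary and work over $Q^=$. The term of (5.1) at $a$ has the full exceptional collection $E_J=\boxtimes_PE_{J\cap P}$. Call $b=a-e_J$ the *type* of $E_J$. By (E3), the functors $d_h^*$ preserve types.

Let $\mathcal G_b$ be the category of objects all of whose components are generated by objects of type $b$. It is the limit of a diagram whose nonzero terms are copies of $\mathrm{Mod}$, with equivalences between them.

If $b$ has slack at least 2 on an arc with side $h$, then the component at $b$ is a restriction of the zero component at $b+2e_h$. So $\mathcal G_b=0$. If $b$ is admissible, the nonzero terms are indexed by the contractible upward closed set $\{a\ge b\}$. So $\mathcal G_b\simeq\mathrm{Mod}$, and we let $G_b$ be a generator.

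Put $\omega(b)=\sum_hh\,b_h$, where each side is identified with its number. A nonzero morphism between distinct $E_J$ strictly lowers $\omega$. For each threshold, the types above and below it give a semiorthogonal decomposition of every term. Both parts are preserved by the $d_h^*$, so these decompositions pass to the limit.

Consequently, a finite object has a finite filtration whose layers are tensor products of the $G_b$ with perfect modules. By Proposition 5.3, the $G_b$ are compact generators.

For later use, put $V_b=\iota_b(R)$ for admissible $b$. Then $\mathrm{Hom}(V_b,G_{b'})$ is invertible if $b=b'$ and zero otherwise. We call $\mathrm{Hom}(V_b,x)$ the **multiplicity** of $G_b$ in $x$.

*Morphisms.* Let $R=\mathbb F_2$. By Lemma 6.3, $\mathcal F(S)_\kappa$ is the homotopy limit of the derived categories of the $\bigotimes_P\mathsf A^P_a$. The object $G_b$ is represented in the strict limit by the family with value $J$ at $b+e_J$ and zero elsewhere.

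For $G_b$ and $G_{b'}$, the diagram (5.2) is supported on $\{a\ge b,b'\}$. This set is a product over the arcs. If an arc with sides $h,h'$ lies in $s(b)$, and $b$ and $b'$ agree on both sides, then its factor is the three-element poset $\{b,b+e_h,b+e_{h'}\}$. Every other factor has at most one element.

Forget the differential and split the diagram according to the set $\rho$ of moving strands. Each summand is an external tensor product of cospans
$$\mathbb F_2\to\mathbb F_2\leftarrow\mathbb F_2,\qquad\mathbb F_2\to0\leftarrow0,\qquad0\to0\leftarrow\mathbb F_2,$$
according to whether $\rho$ touches neither side of the arc, the side $h$, or the side $h'$.

These cospans have no higher limits. So the strict limit of the morphism complexes is quasi-isomorphic to their homotopy limit. The strict limit has one basis element for each $\rho$, namely the sum over all ways of adding the horizontal strands. With its product and differential, it is $\widetilde{\mathcal A}(Z,k)$. ∎

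## 7. Heegaard Floer spectra

Let $S$ have genus $g\ge1$, one boundary component and one marked point. Put $\mathcal F=\mathcal F(S)_g$. In this section the boundary side counts as an arc.

For an arc $\gamma$, let $\mathcal I_\gamma\subseteq\mathcal F$ be generated by the images of the $\iota_a$ with positive slack on $\gamma$. By the gluing formula, this does not depend on the tessellation containing $\gamma$. For a set $\Gamma$ of arcs, let $\mathcal I_\Gamma$ be generated by the $\mathcal I_\gamma$ with $\gamma\in\Gamma$.

Let $\alpha$ be a system of $g$ disjoint simple closed curves with connected complement. Let $\mathcal H_\alpha\subseteq\mathcal F$ be the right orthogonal of all $\mathcal I_\gamma$ with $\gamma$ disjoint from $\alpha$.

We show below that $\mathcal H_\alpha$ is a product of copies of $\mathrm{Mod}$, indexed by a torsor $\Lambda_\alpha$ under $H_1(S)/\langle\alpha\rangle$, and that the $\tau_t$ permute the factors accordingly. Let $\mathsf H_{\alpha,u}$ be a generator of the factor $u\in\Lambda_\alpha$. For our two rings $R$, it is determined up to suspension.

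Take a pointed Heegaard diagram of a closed connected oriented 3-manifold $Y$. Removing a disk around the base point gives a triple $(S,\alpha,\beta)$. Over the sphere spectrum, define
$$\widehat{\mathcal X}(Y,\mathfrak s)=\mathrm{Hom}(\mathsf H_{\alpha,u},\mathsf H_{\beta,v}),\qquad\mathfrak s=[u,v]\in(\Lambda_\alpha\times\Lambda_\beta)/H_1(S).$$
The indexing set is a torsor under $H_1(Y)$.

**Theorem 7.1.**

1. *Up to reindexing and suspension of its members, the family $\widehat{\mathcal X}(Y,\mathfrak s)$ depends only on $Y$.*
2. *If $Y$ is a rational homology sphere, these spectra are finite. The indexing set can then be identified with $\mathrm{Spin}^c(Y)$ so that*
$$H_*(\widehat{\mathcal X}(Y,\mathfrak s);\mathbb F_2)\cong\widehat{HF}(Y,\mathfrak s;\mathbb F_2)$$
*as relatively graded groups.*

### 7.1. Handlebodies

**Lemma 7.2.** *Let $V$ be a polygon (resp. an annulus) with a chosen boundary side $r$. The levels of $\mathcal F(V)$ of weight at least 1 (resp. at least 2) are generated by the images of the $d_h$ with $h\ne r$.*

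*Proof.* For a polygon, the monomials avoiding $r$ generate.

Cut an annulus along one arc $\delta$ into a polygon. A level of weight $w$ is then generated by objects $\iota_b(R)$, where $b$ has total slack $w$ and no slack on $r$. Such an object vanishes if the slack on $\delta$ is at least 2. So for $w\ge2$, every nonzero generator has slack on a boundary side other than $r$. ∎

Suppose that $\gamma_1,\gamma_2,\gamma_3$ bound a triangle. Slack on $\gamma_3$ can be traded for weight on the triangle. The lemma therefore gives the **triangle rule** $\mathcal I_{\gamma_3}\subseteq\mathcal I_{\{\gamma_1,\gamma_2\}}$.

**Proposition 7.3.** *The category $\mathcal H_\alpha$ has the form described above. Each $\mathsf H_{\alpha,u}$ has compact components, and its support is finite modulo $\langle\alpha\rangle$.*

*Proof.* The complement of $\alpha$ is a disk with $2g$ holes. Choose disjoint arcs encircling the holes, and triangulate the remaining $(2g+1)$-gon. Let $\Gamma$ consist of all these arcs and the boundary side. It cuts $S$ into triangles and $g$ annuli.

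We claim that $\mathcal I_\gamma\subseteq\mathcal I_\Gamma$ for every arc $\gamma$ disjoint from $\alpha$. Put $\gamma$ in minimal position with $\Gamma$. If there are no crossings, then $\gamma\in\Gamma$. Otherwise follow an arc of $\Gamma$ from the marked point to its first crossing with $\gamma$, and surger $\gamma$ along this segment. The two resulting arcs have fewer crossings and bound a triangle with $\gamma$. The claim follows by induction and the triangle rule.

Now apply the gluing formula to $\Gamma$. An object lies in $\mathcal H_\alpha$ if and only if all its components with positive slack vanish. So $\mathcal H_\alpha$ is a product over the fluxes without slack. Each factor is the tensor product, over the pieces, of the joint kernels of the $d_h^*$.

By Lemma 7.2, these kernels vanish unless the triangles have weight 0 and the annuli have weight at most 1. The total weight is $g$, so every annulus has weight exactly 1. The fluxes with these weights form a torsor under the first homology of the dual graph of $\Gamma$, which is $H_1(S)/\langle\alpha\rangle$.

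It remains to compute the joint kernel for an annulus in weight 1. Glue the annulus from a quadrilateral along the sides $0$ and $2$. By the table in Lemma 4.5, the right orthogonal of $L_1$ and $L_3$ consists of the objects $(0\to N=N)$. On this subcategory both $d_0^*$ and $d_2^*$ are equivalences to $\mathrm{Mod}$.

So the joint kernel is the limit of a zigzag of equivalences between copies of $\mathrm{Mod}$. It is equivalent to $\mathrm{Mod}$, and its generator has the stated components and support. ∎

**Proposition 7.4.** *If $\alpha'$ arises from $\alpha$ by a handleslide, then $\mathcal H_{\alpha'}=\mathcal H_\alpha$.*

*Proof.* Let $\alpha_1,\alpha_2,\alpha_1'$ bound a pair of pants. The complement of the pants and of $\alpha_3,\dots,\alpha_g$ is a disk with holes. Choose a system $\Gamma_0$ in it as above. It cuts $S$ into triangles, $g-2$ annuli, and a pair of pants with sides $s_1,s_2,s_3$ parallel to $\alpha_1,\alpha_2,\alpha_1'$.

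Add arcs $\gamma_1$ and $\gamma_2$ inside the pants, based at the vertex of $s_3$ and encircling $s_1$ and $s_2$. This gives a system $\Gamma$ for $\alpha$.

We show that $\mathcal I_{\gamma_1}\subseteq\mathcal I_{\Gamma_0}$. The arc $\gamma_1$ cuts the pants into two annuli. Consider a flux $a$ on $\Gamma_0\cup\{\gamma_1\}$ with slack on $\gamma_1$. We may assume that this slack is 1.

Modulo $\mathcal I_{\Gamma_0}$, we may also assume that there is no other slack, that the triangles have weight 0, and that the other $g-2$ annuli have weight at most 1. Then one of the two annuli next to $\gamma_1$ has weight at least 1. Trading the slack for weight on this annulus gives it weight at least 2. By Lemma 7.2 with $r=\gamma_1$, the image of $\iota_a$ lies in $\mathcal I_{\Gamma_0}$.

The same holds for $\gamma_2$, so $\mathcal I_\Gamma=\mathcal I_{\Gamma_0}$. By symmetry, $\mathcal H_\alpha$ and $\mathcal H_{\alpha'}$ are both the right orthogonal of $\mathcal I_{\Gamma_0}$. ∎

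### 7.2. Invariance

*Proof of Theorem 7.1(1).* Pointed Heegaard diagrams of $Y$ are related by diffeomorphisms, by isotopies and handleslides avoiding the base point, and by stabilizations [OS04]. Diffeomorphisms and isotopies do not affect the construction. Handleslides are covered by Proposition 7.4.

For stabilization, first consider the one-holed torus $S_1$ with curves $\alpha_0,\beta_0$ meeting once. Glue it from a pentagon with sides $r,4,3,2,1$, matching $1$ with $3$ and $2$ with $4$.

The pentagon components of $\mathsf H_{\alpha_0}$ are right orthogonal to $L_r,L_2,L_4$. By Proposition 4.6, the nonzero ones are $\sim\mathrm{fib}(E_1\to E_3)$. Those of $\mathsf H_{\beta_0}$ are likewise $\sim\mathrm{fib}(E_2\to E_4)$. The mapping module between these two objects is invertible. The two supports are lines in the two coordinate directions. They meet in exactly one flux, which is maximal.

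The stabilized surface is obtained by gluing $S$ and $S_1$ to two sides of a triangle. Apply the proof of Proposition 7.3 to a system $\Gamma$ containing this triangle. It shows that the new handlebody objects have a single nonzero component with respect to this decomposition. It lies in $\mathcal F(S)_g\otimes\mathcal F(S_1)_1$, and equals $\mathsf H_{\alpha,u}\boxtimes\mathsf H_{\alpha_0,u_0}$ or $\mathsf H_{\beta,v}\boxtimes\mathsf H_{\beta_0,v_0}$, respectively.

By (5.2) and the computation on the torus, the new mapping spectrum is $\sim\mathrm{Hom}(\mathsf H_{\alpha,u},\mathsf H_{\beta,v})$. Finally, $H_1(S_1)$ acts transitively on the pairs $(u_0,v_0)$, so the indexing set is unchanged. ∎

### 7.3. Homology

We use the following results of bordered Floer theory over $\mathbb F_2$. A formal tessellation of $S$, with pointed matched circle $Z$, parametrizes the boundary of any handlebody $U$ which bounds the capped surface.

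- **(B1)** [LOT18, LOT14] The handlebody has a finite bounded type D structure $\widehat{CFD}(U)$, that is, a twisted complex over $\mathcal A(Z,g)$. It is graded by a transitive set for the grading group, whose stabilizers project isomorphically onto $\ker(H_1(S)\to H_1(U))$. It is well defined up to graded homotopy equivalence. For the standard parametrization, it is equivalent to a type D structure with one generator. The idempotent of this generator consists of the $g$ handles whose cores are meridians.

- **(B2)** [LOT14, LOT15] Let $Z'$ arise from $Z$ by sliding a foot of a handle $B$ over a handle $C$. Let $\sigma$ and $\sigma'$ be the short intervals between the sliding foot and the adjacent foot of $C$, before and after the slide. The reparametrization acts on $\widehat{CFD}$ by an invertible graded bimodule. This bimodule has one generator from each idempotent $s$ of $Z'$ to the idempotent $s$ of $Z$. If $B\in s$ and $C\notin s$, it has one more, to $(s\setminus B)\cup C$. Its operations preserve the multiplicities away from $\sigma$ and $\sigma'$.

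- **(B3)** [LOT11, LOT18] The morphism complex from $\widehat{CFD}(U_\alpha)$ to $\widehat{CFD}(U_\beta)$ computes $\widehat{HF}(-U_\alpha\cup U_\beta)$ with its relative grading. The $\mathbb Z$-orbits of its grading set correspond to the $\mathrm{Spin}^c$ structures.

We orient Heegaard diagrams so that $Y=-U_\alpha\cup U_\beta$ in the conventions of these references.

By Remark 6.2, pulling back the grading lifts $\widehat{CFD}(U)$ to a module over $\widetilde{\mathcal A}(Z,g)$. The lift has a finite filtration by sums of suspensions of representable modules. It is unique up to translation and suspension.

For a flux $b$ on $Z$, let $\bar b$ be obtained by merging the two ends of $\sigma$ and adding their values. Define $\bar b'$ on $Z'$ in the same way, using $\sigma'$. An admissible flux $b$ is determined by $\bar b$ and $s(b)$.

Call an admissible $b$ **adjacent** to $b'$ if $\bar b=\bar b'$ and their idempotents are related as in (B2). The bimodule lifts to an equivalence $\Theta$ of derived categories of the covers. The object $\Theta G_{b'}$ is a twisted complex with one copy of each adjacent $G_b$.

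**Lemma 7.5.** *Let $T_0,\dots,T_m$ be formal tessellations related by successive arcslides, and let $\Theta$ be the composite of the corresponding equivalences. Use $T_0$ to identify $\mathcal F$ with $D(\widetilde{\mathcal A}(Z_0,g))$. Then $\Theta$ sends the representable module at $b$ to a suspension of the generator $G_b$ associated with $T_m$.*

*Proof.* Consider one arcslide from $T$ to $T'$. It is performed by cutting off the triangle at the corner $\sigma$ and regluing it along the arc $C$. The new arc $C'$ takes the role of $C$. The remaining polygon carries the flux $\bar b$.

If $C\notin s(b)$, then $V_b\sim V'_{b'}$ for the flux $b'$ with $\bar b'=\bar b$ and the same idempotent.

If $C\in s(b)$, trade the slack on $C$ for weight on the triangle, and use the cofiber sequence relating its three sides. This expresses $V_b$ as an extension of two objects. They are suspensions of the $V'_{b'}$ with $\bar b'=\bar b$ in which the slack has moved to $C'$ or to $B$. The second one vanishes if $B\in s(b)$.

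It follows that $G'_{b'}$ has multiplicity one at the adjacent fluxes and zero elsewhere. If there is one adjacent flux $b$, then $G'_{b'}\sim G_b$. If there are two, they differ by the chord $\sigma$, which spans the morphisms between them. Since $G'_{b'}$ is indecomposable, it is $\sim$ the cone of this morphism.

The image of a representable module under the equivalence in (B2) is also indecomposable, so it has the same description. This description is preserved by any exact equivalence which preserves the $G_b$ up to suspension. The lemma follows by induction on $m$. ∎

*Proof of Theorem 7.1(2).* Since $Y$ is a rational homology sphere, $\langle\alpha\rangle\cap\langle\beta\rangle=0$. By Proposition 7.3 and the remark at the start of §5.3, the supports of $\mathsf H_{\alpha,u}$ and $\mathsf H_{\beta,v}$ meet in a finite set. So (5.2) is a finite limit of finite spectra, and it commutes with base change. From now on let $R=\mathbb F_2$.

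Fix a formal tessellation $T_0$, and let $\widetilde N\in\mathcal F$ be a lift of $\widehat{CFD}(U_\alpha)$. We show that $\widetilde N\sim\mathsf H_{\alpha,u}$ for some $u$.

Any formal tessellation $T$ is connected to $T_0$ by arcslides [ABP09]. The compact objects $V_b$ are determined by their duality with the $G_b$. By Lemma 7.5 and (B2), the multiplicities of $\widetilde N$ with respect to $T$ are therefore those of a lift of $\widehat{CFD}(U_\alpha)$ parametrized by $T$.

Suppose that $T$ is standard for $\alpha$, and that $\gamma\in T$ is disjoint from $\alpha$. The category $\mathcal I_\gamma$ is generated by the $V_b$ with $\gamma\in s(b)$, since the monomials avoiding the root generate. The idempotent in (B1) consists of the arcs of $T$ which cross $\alpha$. Hence $\widetilde N$ is right orthogonal to $\mathcal I_\gamma$.

The diffeomorphisms preserving $\alpha$ act transitively on the arcs which encircle a single hole of its complement. So $\widetilde N$ is right orthogonal to $\mathcal I_\gamma$ for all such arcs. By the triangle rule, it is right orthogonal to $\mathcal I_\Gamma$, and so it lies in $\mathcal H_\alpha$.

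For a standard $T$, the multiplicities of $\widetilde N$ are one-dimensional along a single $\langle\alpha\rangle$-orbit and zero elsewhere. Each $\mathsf H_{\alpha,u}$ has nonzero multiplicities along at least one whole orbit. Thus $\widetilde N\sim\mathsf H_{\alpha,u}$ for a single $u$. Distinct values of $u$ give distinct sets of fluxes with nonzero multiplicity, so translating the lift translates $u$. The same holds for $\beta$.

Because the lifts have finite filtrations by sums of representables, $\mathrm{Hom}(\mathsf H_{\alpha,u},\mathsf H_{\beta,v})$ is their morphism complex as twisted complexes. A basis element of the complex in (B3) lifts to it exactly when its grading lies in the $\mathbb Z$-orbit determined by $[u,v]$. The lift is then unique, because $\langle\alpha\rangle\cap\langle\beta\rangle=0$. So the mapping complex is the summand of (B3) for one $\mathrm{Spin}^c$ structure, and each summand occurs for exactly one class $[u,v]$. ∎

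We have not determined whether the refinement carries more information than homology.

**Question 7.6.** Is there a rational homology sphere $Y$ for which some $\widehat{\mathcal X}(Y,\mathfrak s)$ is not a wedge of Moore spectra? In particular, can $\mathrm{Sq}^2$ act nontrivially on its cohomology?
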